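\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[lem]{Remark}
\numberwithin{equation}{section}
\newcommand\CC{\mathbb C}
\newcommand\ZZ{\mathbb Z}
\newcommand\cH{\mathcal H}
\newcommand\eps{\varepsilon}
\newcommand\op{{\mathrm{op}}}
\newcommand\U{\mathrm U}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\defect}{def}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Energy gap in arbitrary rank]{Energy gap for Yang--Mills connections of arbitrary rank and stability of the fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The constant in the $L^{d/2}$ energy gap for Yang--Mills connections over a closed Riemannian manifold depends in general on the structure group. We prove that a gap holds uniformly in the rank, for approximate as well as exact solutions, if and only if the fundamental group is stable in the Frobenius norm. In that case the {\L}ojasiewicz--Simon inequality holds with exponent $1/2$, and the distance to the flat connections is bounded linearly by the curvature, with constants independent of the rank. The same criterion characterizes the gap for exact solutions alone over three-manifolds and over manifolds whose fundamental group has property (T). For finitely presented groups, we deduce that Frobenius stability always has a linear rate, is a commensurability invariant, and forces all unitary representation varieties to be smooth.
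\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}
Let $(X,g)$ be a closed, connected Riemannian manifold of dimension $d$ and let $G$ be a compact Lie group. Feehan \cite[Theorem 1]{Fe} proved that a Yang--Mills $G$-connection with $\|F_A\|_{L^{d/2}}\le\eps(g,G)$ is flat, with no hypothesis on the curvature of $g$. In this article we study when the constant can be chosen independently of $G$.

To compare different groups, we embed them in unitary groups and use the Frobenius norm $|\xi|=(\tr\xi^*\xi)^{1/2}$, not divided by the rank. A \emph{connection} is a smooth unitary connection on a Hermitian vector bundle of any finite rank. A constant is \emph{uniform} if it does not depend on the connection, the bundle or the rank. We say that $(X,g)$ has a \emph{uniform gap} if there is a uniform $\eps>0$ such that every Yang--Mills connection with $\|F_A\|_{L^{d/2}}\le\eps$ is flat. This can fail. Over a Riemann surface of positive genus, the projectively flat Yang--Mills connections of rank $N$ and degree one \cite{AB} have $\|F_A\|_{L^1}=2\pi/\sqrt N$.

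The relevant condition comes from group theory. Let $\Pi=\langle S\mid R\rangle$ be a finitely presented group. For a map $\phi:S\to\U(N)$, extended to the free group on $S$, set
\[
\defect(\phi)=\max_{r\in R}|\phi(r)-1|,\qquad
\dist(\phi)=\min_{\pi\in\Hom(\Pi,\U(N))}\ \max_{s\in S}|\phi(s)-\pi(s)|.
\]
Following De Chiffre, Glebsky, Lubotzky and Thom \cite{DGLT}, we call $\Pi$ \emph{Frobenius stable} if for every $\eta>0$ there is $\delta>0$, independent of $N$, such that $\defect(\phi)\le\delta$ implies $\dist(\phi)\le\eta$.

\begin{mainthm}[Uniform energy gap and Frobenius stability]\label{thm:main}
Let $(X,g)$ be a closed, connected Riemannian manifold of dimension $d\ge3$, and fix a finite presentation of $\pi_1(X)$. The following are equivalent, where all constants are positive and uniform.
\begin{enumerate}
\item[(a)] The group $\pi_1(X)$ is Frobenius stable.
\item[(b)] \emph{Gap for approximate solutions.} There is $\eps$ such that every sequence of connections, of arbitrary ranks, with $\|F_{A_i}\|_{L^{d/2}}\le\eps$ and $\|d_{A_i}^*F_{A_i}\|_{L^2}\to0$ satisfies $\|F_{A_i}\|_{L^2}\to0$.
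\item[(c)] \emph{Gradient inequality.} There are $\eps,c$ such that $\|F_A\|_{L^{d/2}}\le\eps$ implies
\[
\|d_A^*F_A\|_{L^2}\ge c\,\|F_A\|_{L^2}.
\]
\item[(d)] \emph{Distance estimate.} There are $\eps,C$ such that, if $\|F_A\|_{L^{d/2}}\le\eps$, then Yang--Mills gradient flow from $A$ exists for all time and converges smoothly to a flat connection $\Gamma$ with
\[
\|A-\Gamma\|_{L^p}\le C\|F_A\|_{L^p}\quad\text{for }p=2\text{ and }p=\infty.
\]
\item[(e)] \emph{Linear stability.} There are $\delta,C$ such that $\defect(\phi)\le\delta$ implies $\dist(\phi)\le C\defect(\phi)$.
\item[(f)] \emph{Bounded stability.} There are $\delta,K$ such that, if $\phi:S\to\U(N)$ has $\defect(\phi)\le\delta$, then there are a representation $\pi:\pi_1(X)\to\U(N')$, for some $N'$, and a linear map $w:\CC^{N'}\to\CC^N$ of operator norm at most one, with
\[
|ww^*-1|\le K,\qquad |\phi(s)w-w\pi(s)|\le K\quad\text{for all }s\in S.
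\]
\end{enumerate}
\end{mainthm}

In particular, conditions (b), (c) and (d) depend neither on the metric nor on the manifold, beyond its fundamental group. There are no intermediate cases. A uniform gradient inequality with any exponent implies (b), and so holds with the optimal exponent. If (d) fails, then the distance to the flat connections is not even bounded on the set of connections with small curvature (Remark \ref{rmk:unbounded}).

\begin{maincor}[Energy gap independent of the structure group]\label{cor:gap}
If $d\ge3$ and $\pi_1(X)$ is Frobenius stable, then there is $\eps=\eps(g)>0$ such that, for every $N$ and every closed subgroup $G\subset\U(N)$, each Yang--Mills $G$-connection with $\|F_A\|_{L^{d/2}}\le\eps$ is flat.
\end{maincor}

Frobenius stable groups include the virtually free groups, the groups with $H^2(\Pi;\cH)=0$ for every unitary representation $\cH$ \cite{DGLT}, and many lattices in semisimple groups of higher rank \cite{BLSW}. The converse of Corollary \ref{cor:gap} requires the construction of exact solutions. We prove it in two cases and leave it open in general.

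\begin{mainthm}[Necessity of stability for the gap]\label{thm:converse}
Suppose that $d=3$, or that $d\ge3$ and $\pi_1(X)$ has Kazhdan's property \emph{(T)}. Then $(X,g)$ has a uniform gap if and only if $\pi_1(X)$ is Frobenius stable. When $d=3$, this happens if and only if $\pi_1(X)$ is virtually free.
\end{mainthm}

By the work of Schoen--Yau, Gromov--Lawson and Perelman, a closed orientable three-manifold has virtually free fundamental group exactly when it admits a metric of positive scalar curvature. So in dimension three, a topological form of the curvature hypothesis removed in \cite{Fe} is precisely what a uniform gap requires.

Every finitely presented group is the fundamental group of a closed four-manifold, so Theorem \ref{thm:main} also has consequences that do not mention connections.

\begin{maincor}[Structure of Frobenius stable groups]\label{cor:groups}
Let $\Pi$ be a finitely presented group.
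\begin{enumerate}
\item Frobenius stability, linear stability and bounded stability of $\Pi$ are equivalent.
\item A subgroup of finite index in $\Pi$ is Frobenius stable if and only if $\Pi$ is.
\item If $\Pi$ is Frobenius stable, then for every $N$ the set $\Hom(\Pi,\U(N))$ is a smooth submanifold of $\U(N)^S$, with tangent space $Z^1(\Pi;\ad\pi)$ at $\pi$.
\end{enumerate}
\end{maincor}

Under a stronger hypothesis on the group, we obtain a gap in the operator norm $|\cdot|_\op$ that also holds over non-compact covering spaces. This answers, for those manifolds, the question about complete manifolds raised in \cite[Section 1.3.1]{Fe}.

\begin{mainthm}[Energy gap over covering spaces]\label{thm:covers}
Suppose that $H^2(\pi_1(X);\cH)=0$ for every unitary representation $\cH$. Then there is $\eps=\eps(g)>0$ such that, over every Riemannian covering space of $X$, finite or infinite, each Yang--Mills connection with $F_A\in L^2$ and $\sup|F_A|_\op\le\eps$ is flat.
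\end{mainthm}

The idea behind Theorem \ref{thm:main} is to replace $A$ by the direct sum of many copies of $A$. This multiplies Frobenius norms by a large factor and leaves the operator norm of the curvature unchanged. The nonlinear error in the equation for a nearby flat connection is controlled by the operator norm. Hence stability at one fixed scale yields a linear inequality at all smaller scales. Gradient flow then carries the conclusion back from the direct sum to $A$ itself.

\subsection{Comparison with previous results}

\subsubsection{Energy gaps and gradient inequalities}
The gap theorems of Bourguignon and Lawson \cite{BL} and Gerhardt \cite{Ge} assume that the curvature term in the Bochner--Weitzenb\"ock formula on two-forms is positive. That method is insensitive to the rank, but applies to few manifolds. The results for complete manifolds in \cite{DM,Ge} also assume positivity.

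Feehan's proof for arbitrary metrics uses compactness of the space of flat $G$-connections and a {\L}ojasiewicz--Simon inequality, and both steps give constants that depend on $G$. For a fixed group, see R{\aa}de \cite{Ra} for the gradient inequality and convergence of the flow in low dimensions, and Dayaprema and Waldron \cite{DW} for parabolic gap theorems.

Uhlenbeck \cite[Corollary 4.3]{UChern} stated a linear bound, in Sobolev norms, for the distance to the flat connections. An example due to Mrowka shows that it fails in general, and Feehan replaced it by a H\"older bound \cite[Theorem 5.1]{Fe}, \cite{Fe2}. Theorem \ref{thm:main} identifies the manifolds over which the $L^2$ and $L^\infty$ forms of the linear bound hold uniformly in the rank. T.~Huang \cite{Hu} derived a gap from the linear bound by pairing the Yang--Mills equation with $A-\Gamma$. Lemma \ref{lem:pairing} is a variant of that computation.

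\subsubsection{Stability of groups}
In \cite{DGLT}, stability is deduced from the vanishing of $H^2$ by an ultraproduct argument and an iteration that reduces the defect. Theorem \ref{thm:covers} adapts that use of ultraproducts. Instability has mostly been proved by constructing approximate representations, such as Voiculescu's matrices for $\ZZ^2$ \cite{Vo} and Glebe's examples for nilpotent groups \cite{Gl}. Condition (f) is a weak form of the flexible stability of Becker and Lubotzky \cite{BeL}, since it allows the dimension to change. We are not aware of earlier proofs of the assertions in Corollary \ref{cor:groups}.

The correspondence between almost flat bundles and approximate representations goes back to Connes, Gromov and Moscovici \cite{CGM}; see also \cite{CD}. It is usually stated in the operator norm. We prove the version that we need in Section \ref{sec:cocycles}.

\subsection{Further research}
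We do not know whether a uniform gap implies Frobenius stability for every closed manifold. The difficulty is that the approximate solutions of Proposition \ref{prop:sums} might drift slowly to a distant flat connection. Property (T) prevents this. For such groups, for instance $\mathrm{SL}(3,\ZZ)$, Theorem \ref{thm:converse} turns the question of stability into the question of existence of Yang--Mills connections with small energy.

\subsection{Outline}
Section \ref{sec:prelim} fixes notation. Section \ref{sec:flow} gives uniform estimates for gradient flow, and Section \ref{sec:cocycles} relates connections to approximate representations. Section \ref{sec:sums} contains the direct sum argument. We prove Theorem \ref{thm:main} and its corollaries in Section \ref{sec:completion}, Theorem \ref{thm:converse} in Section \ref{sec:existence}, and Theorem \ref{thm:covers} in Appendix \ref{app}.

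\section{Preliminaries}\label{sec:prelim}
For linear maps between finite-dimensional Hermitian spaces,
\begin{equation}\label{eq:norms}
|\xi|_\op\le|\xi|,\qquad
|\xi\eta|\le|\xi|_\op|\eta|,\qquad
|\tr(\xi\eta\zeta)|\le|\xi|_\op|\eta|\,|\zeta|,
\end{equation}
and both norms are unchanged by adjoints and by multiplication by unitary maps. For the direct sum of $n$ copies of $\xi$,
\begin{equation}\label{eq:sum}
|\xi^{\oplus n}|=\sqrt n\,|\xi|,\qquad |\xi^{\oplus n}|_\op=|\xi|_\op.
\end{equation}
We extend these norms to tensors using $g$. We write $\|\cdot\|_p$ for the $L^p$ norm defined by $|\cdot|$, write $\|\cdot\|_\op$ for the supremum of $|\cdot|_\op$, and let $(\cdot,\cdot)$ be the real $L^2$ inner product. The symbol $\Delta$ denotes the non-negative Laplacian on functions.

The letters $C$ and $c$ denote uniform positive constants that may change from line to line. Their uniformity always comes from \eqref{eq:norms} and from estimates for scalar functions. We assume $d\ge3$ in Sections \ref{sec:flow} to \ref{sec:existence}.

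\section{A priori estimates for gradient flow}\label{sec:flow}
Let $A_t$ solve $\partial_tA_t=-v_t$, where $F_t=F_{A_t}$ and $v_t=d_{A_t}^*F_t$. For smooth initial data, a smooth solution exists for as long as $\|F_t\|_\infty$ stays bounded, and a bound on $F_t$ gives bounds on all its covariant derivatives at later times \cite{Do,We}. The standard evolution equations give $d_{A_t}^*v_t=0$ and $\frac d{dt}\|F\|_2^2=-2\|v\|_2^2$. Their nonlinear terms are commutators with a factor $F$, so \eqref{eq:norms} yields
\begin{align}
(\partial_t+\Delta)|F|^2&\le-2|\nabla F|^2+C(1+|F|_\op)|F|^2,\label{eq:B0}\\
(\partial_t+\Delta)|\nabla F|^2&\le C(1+|F|_\op)|\nabla F|^2+C|F|^2,\label{eq:B1}\\
\frac d{dt}\|v\|_2^2&\le-2\|d_Av\|_2^2+C\int_X|F|\,|v|^2.\label{eq:Bv}
\end{align}
By Kato's inequality, $u=|F|$ satisfies, in the weak sense,
\begin{equation}\label{eq:scalar}
(\partial_t+\Delta)u\le C(1+u)u.
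\end{equation}

\begin{lem}[Uniform estimates for the flow]\label{lem:flow}
There is a uniform $\eps_0>0$ such that, if $\eps:=\|F_0\|_{d/2}\le\eps_0$, then the flow exists for all time and
\begin{enumerate}
\item $\|F_t\|_{d/2}\le C\eps$ for $t\ge0$;
\item $\|F_t\|_\infty+\|\nabla F_t\|_\infty\le C\min\{\eps,\|F_{t-1}\|_2\}$ for $t\ge1$;
\item $\|v_t\|_2\le C\|v_0\|_2$ and $\|v_t\|_\infty\le Ct^{-1/2}\|F_0\|_\infty$ for $0<t\le1$.
\end{enumerate}
If $\|v_t\|_2$ decays exponentially, then $A_t$ converges smoothly to a Yang--Mills connection.
\end{lem}

\begin{proof}
We first work on the part of $[0,1]$ where the flow exists.

\emph{Step 1: the critical norm.} Put $s=d/2>1$. From \eqref{eq:scalar},
\[
\frac d{dt}\int u^s\le-c\|\nabla u^{s/2}\|_2^2+C\int u^s+C\int u^{s+1}.
\]
The H\"older and Sobolev inequalities bound the last integral by $C\|u\|_s(\|\nabla u^{s/2}\|_2^2+\int u^s)$. Thus $\frac d{dt}\int u^s\le C\int u^s$ while $\|u\|_s$ is small, and a continuity argument gives $\|u(t)\|_s\le C\eps$.

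\emph{Step 2: the supremum.} For $\tau\le1$ and $p\ge1$, the heat operator $e^{-\tau\Delta}$ has norm at most $C\tau^{-d/2p}$ from $L^p$ to $L^\infty$. Let $t\|u(t)\|_\infty$ attain its maximum over a compact interval $[0,t_1]$ at $t_0$. Put $m=\|u(t_0)\|_\infty$ and $\tau=\min\{t_0/2,1/m\}$. On $[t_0-\tau,t_0]$ we have $u\le2m$, and hence $(\partial_t+\Delta)u\le C\tau^{-1}u$. Comparison with the heat equation gives $m\le C\eps/\tau$. For small $\eps$ this excludes $\tau=1/m$, so
\begin{equation}\label{eq:sup}
\|F_t\|_\infty\le C\eps/t.
\end{equation}
The flow therefore exists on $[0,1]$. Since $u\le1$ on $[1/2,1]$, the same comparison with $p=2$ gives
\begin{equation}\label{eq:L2sup}
\|F_t\|_\infty\le C\|F_{1/2}\|_2\le C\|F_0\|_2\quad\text{for }t\in[3/4,1].
\end{equation}
Let $M=\|F_0\|_\infty$. By \eqref{eq:scalar} and the maximum principle, $\|F_t\|_\infty\le2M$ for $t\le c/(1+M)$. For larger $t\le1$, we use \eqref{eq:sup} and $\eps\le C\min\{1,M\}$. Altogether,
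\begin{equation}\label{eq:supsup}
\|F_t\|_\infty\le C\|F_0\|_\infty\quad\text{for }t\in[0,1].
\end{equation}

\emph{Step 3: derivatives.} Suppose that $|F|\le M'$ on $[t_0,t_0+\tau]$, with $\tau\le1$ and $M'\tau\le1$. For a large uniform $\Lambda$, equations \eqref{eq:B0} and \eqref{eq:B1} give
\[
(\partial_t+\Delta)\bigl((t-t_0)|\nabla F|^2+\Lambda|F|^2\bigr)\le C(1+M')M'^2.
\]
Hence $\|\nabla F_{t_0+\tau}\|_\infty\le C\tau^{-1/2}M'$. On $[3/4,1]$, this combines with \eqref{eq:sup} and \eqref{eq:L2sup} to give (2) at $t=1$. On $[t/2,t]$, it combines with \eqref{eq:sup} and \eqref{eq:supsup} to give the second estimate in (3).

Since $d_A^*v=0$, the Weitzenb\"ock formula gives $\|d_Av\|_2^2\ge\|\nabla v\|_2^2-C\int(1+|F|)|v|^2$. By the Kato and Sobolev inequalities, $\int|F||v|^2\le C\eps(\|\nabla v\|_2^2+\|v\|_2^2)$. So \eqref{eq:Bv} gives $\frac d{dt}\|v\|_2^2\le C\|v\|_2^2$, which proves the first estimate in (3).

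\emph{Step 4: large times.} We restart the flow at integer times. By induction, \eqref{eq:L2sup} and monotonicity of the energy,
\[
\|F_j\|_\infty\le C\|F_{j-1}\|_2\le C\|F_1\|_2\le C\eps\quad\text{for }j\ge2,
\]
with constants independent of $j$. After decreasing $\eps_0$, the induction continues for all $j$ and gives (1). Restarting at $t-1$ gives (2).

Finally, all covariant derivatives of $v_t$ are bounded for $t\ge2$. If $\|v_t\|_2$ decays exponentially, then so do all these derivatives, by interpolation. Smooth convergence follows by integrating in $t$.
\end{proof}

\section{Almost flat connections and approximate cocycles}\label{sec:cocycles}
Fix a finite cover of $X$ by small convex geodesic balls $B_1,\dots,B_m$. An \emph{approximate cocycle} is a collection of matrices $h_{ij}\in\U(N)$, one for each non-empty $B_i\cap B_j$, with $h_{ii}=1$ and $h_{ji}=h_{ij}^{-1}$. Its \emph{defect} is the maximum of $|h_{ij}h_{jk}-h_{ik}|$ over the non-empty triple intersections. Cocycles of defect zero define flat bundles.

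Choose a maximal tree in the nerve of the cover. The remaining edges generate $\pi_1(X)$, with one relation for each triangle. A substitution $h_{ij}\mapsto k_ih_{ij}k_j^{-1}$, with $k_i\in\U(N)$, preserves the defect and can make $h$ trivial on the tree. Then $h$ is a map from these generators to $\U(N)$. Passing to another finite presentation amounts to substituting finitely many fixed words. By unitary invariance and the triangle inequality, this changes the quantities in (a), (e) and (f) by at most fixed factors and fixed multiples of the defect. We may therefore read those conditions as statements about approximate cocycles. In particular, (f) says that each $h$ of defect at most $\delta$ admits an exact cocycle $h'$, of some rank $N'$, and maps $w_i:\CC^{N'}\to\CC^N$ with
\begin{equation}\label{eq:bounded}
|w_i|_\op\le1,\qquad |w_iw_i^*-1|\le K,\qquad |h_{ij}w_j-w_ih'_{ij}|\le K.
\end{equation}

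We say that a connection $A$ on $E$ is \emph{$\delta$-close} to $h$ if there are unitary trivializations $\tau_i:B_i\times\CC^N\to E|_{B_i}$, with connection forms $a_i$, such that everywhere
\[
|a_i|\le\delta,\qquad |\tau_i^{-1}\tau_j-h_{ij}|\le\delta.
\]
In that case $h$ has defect at most $3\delta$.

\begin{lem}[From a connection to a cocycle]\label{lem:tococycle}
Every connection $A$ is $C\|F_A\|_\infty$-close to an approximate cocycle. The same holds with the operator norm in place of the Frobenius norm throughout.
\end{lem}

\begin{proof}
Let $\tau_i$ be the radial gauge on $B_i$. Then $a_i$ is an integral of the curvature along radii \cite[Lemma 2.1]{URem}, so it is bounded by $C\sup|F_A|$ in either norm. The transition function $\tau_{ij}=\tau_i^{-1}\tau_j$ satisfies $d\tau_{ij}=\tau_{ij}a_j-a_i\tau_{ij}$. Let $h_{ij}$ be its value at a chosen point of the convex set $B_i\cap B_j$, using the same point for $h_{ji}$.
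\end{proof}

\begin{lem}[From a cocycle to a connection]\label{lem:toconnection}
If $h$ has defect $\delta$, smaller than a uniform constant, then there is a connection $A$ that is $C\delta$-close to $h$ and has $\|F_A\|_\infty\le C\delta$.
\end{lem}

\begin{proof}
Choose real functions $\chi_i\in C_c^\infty(B_i)$ with $\sum\chi_i^2=1$. Define a self-adjoint endomorphism of $X\times(\CC^N)^m$ by $Q=(\chi_i\chi_jh_{ij})_{ij}$. Over $B_k$, the column $\sigma_k=(\chi_ih_{ik})_i$ is an isometry from $\CC^N$ to $(\CC^N)^m$, and $\sigma_k^*d\sigma_k=\sum\chi_i\,d\chi_i=0$. The projection $P_k=\sigma_k\sigma_k^*$ satisfies $|Q-P_k|+|d(Q-P_k)|\le C\delta$ on $B_k$.

The spectrum of $Q$ therefore lies near $\{0,1\}$. Let $P$ be the spectral projection for the part near $1$. Then
\[
P-P_k=\frac1{2\pi i}\oint_{|z-1|=1/2}(z-Q)^{-1}(Q-P_k)(z-P_k)^{-1}\,dz.
\]
The resolvents and their derivatives are bounded in the operator norm, so \eqref{eq:norms} gives $|P-P_k|+|d(P-P_k)|\le C\delta$.

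Let $E$ be the image of $P$, which has rank $N$, and let $A=P\circ d$. Its curvature is $P\,dP\wedge dP\,P$. The corresponding expression for $P_k$ vanishes, because $\sigma_k$ is a parallel frame for $P_k\circ d$. Hence $|F_A|\le C\delta$.

The unitary frames $\tau_k=P\sigma_k(\sigma_k^*P\sigma_k)^{-1/2}$ satisfy $|\tau_k-\sigma_k|+|d(\tau_k-\sigma_k)|\le C\delta$, by the power series for the square root. Thus $|\tau_k^*d\tau_k|\le C\delta$. Finally, $\tau_i^*\tau_j$ is within $C\delta$ of $\sigma_i^*\sigma_j=\sum_l\chi_l^2h_{il}h_{lj}$, which is within $\delta$ of $h_{ij}$.
\end{proof}

\section{Direct sums and the gradient inequality}\label{sec:sums}

\begin{prop}[Approximate solutions at a prescribed energy level]\label{prop:sums}
Suppose that condition \emph{(c)} of Theorem \ref{thm:main} fails. Then there is $c_0>0$ such that, for every $\eta\in(0,1]$, some sequence of connections $A_i$ satisfies
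\[
\|F_{A_i}\|_\infty\le\eta,\qquad
\|F_{A_i}\|_2\ge c_0\eta,\qquad
\|d_{A_i}^*F_{A_i}\|_2\to0,\qquad
\|F_{A_i}\|_\op\to0.
\]
\end{prop}

\begin{proof}
There are non-flat connections $A_i'$ with $\|F_{A_i'}\|_{d/2}\to0$ and $\|d_{A_i'}^*F_{A_i'}\|_2=o(\|F_{A_i'}\|_2)$. Let $A_i''$ be the result of flowing $A_i'$ for time one. By Lemma \ref{lem:flow}(3) and the energy identity,
\[
\|F_{A_i''}\|_2=(1-o(1))\|F_{A_i'}\|_2,\qquad
\|d_{A_i''}^*F_{A_i''}\|_2=o(\|F_{A_i''}\|_2).
\]
Put $\kappa_i=\|F_{A_i''}\|_\infty>0$. By Lemma \ref{lem:flow}(2), $\kappa_i\to0$ and $\kappa_i\le C\|F_{A_i''}\|_2$.

Let $A_i$ be the direct sum of $n_i=\lfloor\eta^2/\kappa_i^2\rfloor$ copies of $A_i''$. By \eqref{eq:sum}, $\|F_{A_i}\|_\infty=\sqrt{n_i}\,\kappa_i$ is at most $\eta$ and tends to $\eta$. Ratios of Frobenius norms are unchanged, which gives the second and third assertions for large $i$. The operator norm is unchanged, so $\|F_{A_i}\|_\op\le C\kappa_i\to0$.
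\end{proof}

The next estimate compares $A$ with a flat bundle that need not be isomorphic to $E$.

\begin{lem}[Pairing with a map from a flat bundle]\label{lem:pairing}
Let $A$ be a connection on $E$, let $E'$ be a flat Hermitian bundle, and let $u:E'\to E$ be a smooth bundle map with $|u|_\op\le1$. Then
\[
\|F_A\|_2^2\le C\|d_A^*F_A\|_2\|\nabla u\|_2
+C\|F_A\|_\op\bigl(\|F_A\|_2\|uu^*-1\|_2+\|\nabla u\|_2^2\bigr).
\]
\end{lem}

\begin{proof}
The curvature of $\Hom(E',E)$ is left multiplication by $F_A$. Hence the one-form $a=(\nabla u)u^*$, with values in $\mathrm{End}\,E$, satisfies $d_Aa=F_Auu^*-\nabla u\wedge\nabla u^*$. Pairing with $F_A$ gives
\[
\|F_A\|_2^2=(d_A^*F_A,a)-\bigl(F_A,F_A(uu^*-1)\bigr)+(F_A,\nabla u\wedge\nabla u^*).
\]
Apply \eqref{eq:norms} to each term, placing the operator norm on one factor $F_A$ in the last two.
\end{proof}

\begin{prop}[Bounded stability implies the gradient inequality]\label{prop:ftoc}
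In Theorem \ref{thm:main}, condition \emph{(f)} implies condition \emph{(c)}.
\end{prop}

\begin{proof}
Fix $\eta\in(0,1]$ so small that the cocycle $h$ given by Lemma \ref{lem:tococycle} has defect at most the constant $\delta$ of (f) whenever $\|F_A\|_\infty\le\eta$. For such a connection $A$, with frames $\tau_i$, choose $h'$ and $w_i$ as in \eqref{eq:bounded}. Let $E'$ be the flat bundle defined by $h'$, with parallel frames $\tau_i'$, and put $u_i=\tau_iw_i(\tau_i')^{-1}$ on $B_i$. Then
\[
|u_i|_\op\le1,\qquad |\nabla u_i|\le C\eta,\qquad |u_iu_i^*-1|\le K,
\]
and on $B_i\cap B_j$,
\[
|u_i-u_j|=|w_ih'_{ij}-\tau_i^{-1}\tau_jw_j|\le K+C\eta.
\]
Let $u=\sum\psi_iu_i$ for a fixed partition of unity subordinate to the cover. On $B_k$ we have $u-u_k=\sum\psi_i(u_i-u_k)$ and $\nabla u=\sum\psi_i\nabla u_i+\sum d\psi_i\,(u_i-u_k)$. It follows that $|u|_\op\le1$ and $|\nabla u|+|uu^*-1|\le C(K+1)$. Lemma \ref{lem:pairing} now gives
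\[
\|F_A\|_2^2\le C(K+1)^2\bigl(\|d_A^*F_A\|_2+\|F_A\|_\op\bigr)
\quad\text{whenever }\|F_A\|_\infty\le\eta.
\]
If (c) failed, the sequence of Proposition \ref{prop:sums} would contradict this inequality.
\end{proof}

\begin{rmk}[Unboundedness of the distance]\label{rmk:unbounded}
Taking $u$ to be the identity in Lemma \ref{lem:pairing} shows that the $L^2$ distance from the connections $A_i$ of Proposition \ref{prop:sums} to the flat connections on the same bundles, if there are any, tends to infinity.
\end{rmk}

\section{Completion of the proof of Theorem \ref{thm:main}}\label{sec:completion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The implications (e)$\Rightarrow$(a)$\Rightarrow$(f) and (c)$\Rightarrow$(b) are immediate. Proposition \ref{prop:ftoc} gives (f)$\Rightarrow$(c). Proposition \ref{prop:sums}, with $\eta$ small, gives (b)$\Rightarrow$(c).

\emph{Proof that \emph{(c)} implies \emph{(d)}.} If $\|F_A\|_{d/2}$ is small enough, then by Lemma \ref{lem:flow}(1) the gradient inequality holds along the whole flow. As long as $F_t\ne0$,
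\[
-\frac d{dt}\|F_t\|_2=\frac{\|v_t\|_2^2}{\|F_t\|_2}\ge c\|v_t\|_2\ge c^2\|F_t\|_2.
\]
Hence $\|F_t\|_2\le e^{-c^2t}\|F_A\|_2$ and $\int_0^\infty\|v_t\|_2\,dt\le c^{-1}\|F_A\|_2$. By Lemma \ref{lem:flow}(2), $\|v_t\|_\infty\le Ce^{-c^2t}\|F_A\|_2$ for $t\ge1$. So $A_t$ converges smoothly to a flat connection $\Gamma$, and the estimate for $p=2$ holds. Using Lemma \ref{lem:flow}(3) on $[0,1]$, we also obtain
\[
\|A-\Gamma\|_\infty\le C\|F_A\|_\infty\int_0^1t^{-1/2}\,dt+C\|F_A\|_2\le C\|F_A\|_\infty.
\]

\emph{Proof that \emph{(d)} implies \emph{(e)}.} Let $h$ have small defect $\delta$, and take $A$ and $\tau_i$ from Lemma \ref{lem:toconnection}. By (d), there is a flat connection $\Gamma$ with $\|A-\Gamma\|_\infty\le C\delta$. Its connection forms in the frames $\tau_i$ are bounded by $C\delta$. Let $\tau_i'$ be the $\Gamma$-parallel frame on $B_i$ that agrees with $\tau_i$ at the center. Integration along radii gives $|\tau_i'-\tau_i|\le C\delta$. The constants $h'_{ij}=(\tau_i')^{-1}\tau_j'$ form an exact cocycle within $C\delta$ of $h$. If $h$ is trivial on the maximal tree, then $h'$ can be made so by matrices $k_i$ within $C\delta$ of the identity. This proves (e).
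\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gap}]
A $G$-connection induces a connection on the associated bundle of rank $N$, with the same forms $F_A$ and $d_A^*F_A$. Apply (c).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:groups}]
Write $\Pi=\pi_1(X)$ for a closed four-manifold $X$. Then (1) is part of Theorem \ref{thm:main}.

For (2), let $\hat X\to X$ be the finite cover defined by the subgroup. Pulling back a connection multiplies $\|F_A\|_2$ and $\|d_A^*F_A\|_2$ by the same fixed factor. Taking the direct image of a connection over $\hat X$, which locally is the direct sum over the sheets, preserves both norms. Since $d/2=2$, condition (c) holds over $X$ if and only if it holds over $\hat X$.

For (3), let $f(\phi)=(\phi(r)-1)_{r\in R}$ and $Z=f^{-1}(0)\subset\U(N)^S$. For $z\in Z$, the kernel of $df_z$ is $Z^1(\Pi;\ad z)$. By (e), every smooth curve $\gamma$ with $\gamma(0)=z$ satisfies
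\begin{equation}\label{eq:tangent}
\dist(\gamma(t),Z)\le Ct\,|df_z(\gamma'(0))|+O(t^2)\quad\text{as }t\downarrow0.
\end{equation}
If $\gamma'(0)$ is a unit vector orthogonal to $\ker df_z$, then the left side is at least $t-O(t^2)$. So the non-zero singular values of $df_z$ are bounded below independently of $z\in Z$, and the rank of $df$ is locally constant along $Z$.

Near a point of $Z$, choose a maximal set of real components of $f$ with independent differentials. They cut out a submanifold $Z'$ that locally contains $Z$ and has $T_zZ'=\ker df_z$ at all nearby $z\in Z$. Suppose that a nearby point $y\in Z'$ does not lie in $Z$, and let $\gamma$ be a shortest unit-speed geodesic in $Z'$ from $Z$ to $y$. The distance in $Z'$ from $\gamma(t)$ to $Z$ equals $t$, which contradicts \eqref{eq:tangent}. Hence $Z=Z'$ locally.
\end{proof}

\section{Existence of Yang--Mills connections with small energy}\label{sec:existence}
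In this section we prove Theorem \ref{thm:converse}. Stability implies a uniform gap by Corollary \ref{cor:gap}. Free groups are stable, having no relations, so finitely generated virtually free groups are stable by Corollary \ref{cor:groups}. It remains to show that a uniform gap fails if $d=3$ and $\pi_1(X)$ is not virtually free, or if $\pi_1(X)$ has property (T) and is not stable.

\subsection{Three-dimensional manifolds}
If $\omega$ is a harmonic form on a finite cover of a closed manifold, then the mean value inequality on disjoint balls gives, at each point $x$ of the base,
\begin{equation}\label{eq:fiber}
\sum_{\hat x\mapsto x}|\omega(\hat x)|^2\le C\|\omega\|_2^2,
\end{equation}
with $C$ independent of the cover.

\begin{lem}[Integral classes with small norm]\label{lem:classes}
Suppose that finite covers $X_j$ of $X$ carry non-zero harmonic two-forms $\omega_j$ with integral periods and $\|\omega_j\|_2\to0$. Then $X$ has no uniform gap.
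\end{lem}

\begin{proof}
There is a line bundle over $X_j$ with a connection of curvature $-2\pi i\omega_j$. Its direct image is a non-flat Yang--Mills connection over $X$. By \eqref{eq:fiber}, the curvature of the direct image tends to zero in $L^\infty$.
\end{proof}

We use the following facts about a closed, orientable, aspherical three-manifold $M$ and its universal cover $\tilde M$.
\begin{itemize}
\item The group $\pi_1(M)$ is residually finite, and some finite cover of $M$ has positive first Betti number \cite{Ag,AFW}.
\item There are no non-zero $L^2$ harmonic one-forms on $\tilde M$, by the theorem of Lott and L\"uck and geometrization \cite[Theorem 4.1]{Lu}.
\item The inequality $\|f\|_6\le C\|df\|_2$ holds for $f\in C_c^\infty(\tilde M)$. Indeed, $\pi_1(M)$ has cohomological dimension three, so it has at least cubic growth by Gromov's theorem, and the inequality is due to Varopoulos \cite{VSC}.
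\end{itemize}

\begin{prop}[Integral classes over aspherical three-manifolds]\label{prop:aspherical}
Every closed, orientable, aspherical Riemannian three-manifold $M$ satisfies the hypothesis of Lemma \ref{lem:classes}.
\end{prop}

\begin{proof}
After passing to a finite cover, choose a homomorphism $\theta:\pi_1(M)\to\ZZ$ and an element $\gamma$ with $\theta(\gamma)=1$. Put $\hat M=\tilde M/\langle\gamma\rangle$. Let $\ell\subset\hat M$ be a loop representing $\gamma$, and let $\omega$ be a compactly supported closed two-form Poincar\'e dual to $\ell$. We claim that
\begin{equation}\label{eq:inf}
\inf\{\|\omega-d\beta\|_2:\beta\in\Omega_c^1(\hat M)\}=0.
\end{equation}

Otherwise the component $\zeta$ of $\omega$ orthogonal to $d\Omega_c^1(\hat M)$ is non-zero. It is closed and coclosed, hence smooth. The closed $L^2$ one-form $*\zeta$ has period $\pm(\zeta,\omega)=\pm\|\zeta\|_2^2\ne0$ on $\ell$. Let $\alpha$ be its multiple with period one. On $\tilde M$ we have $\alpha=du$ with $u\circ\gamma=u+1$.

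Put $u'=\min\{\max\{u,0\},1\}$. The set $\{0\le u<1\}$ is a fundamental domain for $\langle\gamma\rangle$, so $du'\in L^2(\tilde M)$. Since $\tilde M$ has no $L^2$ harmonic one-forms, the closed form $du'$ is an $L^2$ limit of forms $df_n$ with $f_n\in C_c^\infty(\tilde M)$. By the Sobolev inequality, $f_n$ converges in $L^6$ to a function that differs from $u'$ by a constant. But $u'$ takes each of the values $0$ and $1$ on a set of infinite volume. This contradiction proves \eqref{eq:inf}.

The subgroup $\langle\gamma\rangle$ is a retract of a residually finite group, so it is an intersection of subgroups of finite index. Every compact subset of $\hat M$ therefore embeds in an intermediate finite cover $M_j$ \cite[Lemma 1.4]{Sc}. Choose $\beta$ with $\|\omega-d\beta\|_2\le1/j$, and apply this to a compact neighborhood of $\ell$ and of the supports of $\omega$ and $\beta$. We obtain a closed form on $M_j$, of norm at most $1/j$, that is Poincar\'e dual to the image of $\ell$. Its class is integral, and it is non-zero over $\mathbb R$ because $\theta(\gamma)=1$. Let $\omega_j$ be its harmonic representative.
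\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:converse} for $d=3$]
Suppose that $\pi_1(X)$ is not virtually free. Let $X'$ be $X$ if $X$ is orientable, and its orientation cover otherwise. A free product of finitely many finite or infinite cyclic groups and other finite groups is virtually free. So, by the prime decomposition and the sphere theorem, $X'$ has an aspherical summand $M$. Choose a smooth map $f:X'\to M$ of degree one.

Pull back the covers $M_j$ of Proposition \ref{prop:aspherical} to covers $X_j$ of $X'$. The lifted maps $f_j:X_j\to M_j$ have degree one, so the integral classes $[f_j^*\omega_j]$ are non-zero over $\mathbb R$. By \eqref{eq:fiber}, $\|f_j^*\omega_j\|_2\le C\|\omega_j\|_2\to0$. Apply Lemma \ref{lem:classes} to the harmonic representatives.
\end{proof}

\subsection{Fundamental groups with property (T)}
Fix a non-principal ultrafilter on the positive integers.

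\begin{lem}[Limits of almost harmonic forms]\label{lem:limit}
Let $V_n$ be real Hilbert bundles over $X$ with orthogonal connections. Suppose that, in orthogonal trivializations over the balls $B_i$, the connection forms tend to zero and the transition functions differ from constants by $o(1)$, uniformly in the operator norm. Let $v_n$ be $V_n$-valued $k$-forms with
\[
\|v_n\|_2=1,\qquad \|v_n\|_\infty+\|\nabla v_n\|_\infty\le C,\qquad \|dv_n\|_2+\|d^*v_n\|_2\to0.
\]
Then the pointwise ultralimit $v$ is a closed form with values in a flat Hilbert bundle $V$, and its class in $H^k(X;V)$ is non-zero.
\end{lem}

\begin{proof}
Let $\cH$ be the Hilbert space ultraproduct of the model fibers. The limits of the transition functions are constant orthogonal maps of $\cH$ that satisfy the cocycle condition, and so define $V$. In the trivializations, the $v_n$ are uniformly bounded and uniformly Lipschitz. Their pointwise limits define a Lipschitz $V$-valued form $v$.

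Riemann sums approximate the relevant integrals uniformly in $n$. Hence $L^2$ norms, and integrals against scalar test forms, pass to the limit. Thus $\|v\|_2=1$, and $dv=0$ and $d^*v=0$ weakly, so $v$ is smooth. If $v=d\beta$, then $\|v\|_2^2=(d^*v,\beta)=0$, which is false.
\end{proof}

\begin{lem}[Uniform spectral gap on one-forms]\label{lem:T}
If $\pi_1(X)$ has property \emph{(T)}, then there are uniform $\eta_0,\lambda>0$ such that $\|F_A\|_\infty+\|\nabla F_A\|_\infty\le\eta_0$ implies
\[
\|d_Av\|_2^2+\|d_A^*v\|_2^2\ge\lambda\|v\|_2^2\quad\text{for all }v\in\Omega^1(X;\ad E).
\]
\end{lem}

\begin{proof}
Otherwise there are connections $A_n$ with $\|F_{A_n}\|_\infty+\|\nabla F_{A_n}\|_\infty\to0$, and eigenforms $v_n$ of the Hodge Laplacian with $\|v_n\|_2=1$ and eigenvalues tending to zero. By the Weitzenb\"ock formula and its covariant derivative, $e_n=|v_n|^2+|\nabla v_n|^2$ satisfies $\int e_n\le C$ and $\Delta e_n\le Ce_n$. Hence $e_n\le C$.

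By Lemma \ref{lem:tococycle}, Lemma \ref{lem:limit} applies to $V_n=\ad E_n$. It gives a non-zero class in $H^1(X;V)=H^1(\pi_1(X);\cH)$. But property (T) implies that $H^1$ vanishes for every orthogonal representation, by the Delorme--Guichardet theorem \cite[Theorem 2.12.4]{BHV}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:converse} for groups with property \emph{(T)}]
Suppose that $\pi_1(X)$ is not stable, so that (c) fails. Fix a small $\eta$, and run the flow from the connections $A_i$ of Proposition \ref{prop:sums}. By Lemma \ref{lem:flow}(2), $\|F_t\|_\infty+\|\nabla F_t\|_\infty\le C\eta$ for $t\ge1$. Since $d_{A_t}^*v_t=0$, Lemma \ref{lem:T} and \eqref{eq:Bv} give
\[
\frac d{dt}\|v_t\|_2^2\le-(2\lambda-C\eta)\|v_t\|_2^2\le-\lambda\|v_t\|_2^2\quad\text{for }t\ge1.
\]
The flow therefore converges to a Yang--Mills connection $A_i^\infty$ with $\|F_{A_i^\infty}\|_\infty\le C\eta$. Using Lemma \ref{lem:flow}(3) on $[0,1]$,
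\[
\|F_{A_i^\infty}\|_2^2=\|F_{A_i}\|_2^2-2\int_0^\infty\|v_t\|_2^2\,dt
\ge c_0^2\eta^2-C\|d_{A_i}^*F_{A_i}\|_2^2.
\]
The right side is positive for large $i$. Since $\eta$ can be arbitrarily small, there is no uniform gap.
\end{proof}

\appendix

\section{A direct proof of the gap under a cohomological hypothesis}\label{app}
When $H^2$ vanishes for all unitary representations, the gap can be proved without the flow, and the proof applies to covering spaces.

\begin{proof}[Proof of Theorem \ref{thm:covers}]
Suppose, to the contrary, that there are covers $X_n\to X$ and Yang--Mills connections $A_n$ on bundles $E_n\to X_n$, with curvatures $F_n$, such that
\[
0<\mu_n:=\|F_n\|_2<\infty,\qquad \eps_n:=\|F_n\|_\op\to0.
\]
A Yang--Mills connection is a stationary solution of the flow. So \eqref{eq:B0} and \eqref{eq:B1} show that $e_n=|F_n|^2+|\nabla F_n|^2$ satisfies $\Delta e_n\le Ce_n$. Integrating \eqref{eq:B0} against a cutoff bounds $\int e_n$ over a ball of fixed small radius by $C\int|F_n|^2$ over the doubled ball. The mean value inequality, summed over a fiber, gives
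\begin{equation}\label{eq:fibersum}
\sum_{\hat x\mapsto x}e_n(\hat x)\le C\mu_n^2\quad\text{for every }x\in X.
\end{equation}

Let $V_n$ be the Hilbert bundle over $X$ whose fiber at $x$ is the $\ell^2$ sum of the fibers of $\ad E_n$ over $x$. Trivialize it using radial gauges on each sheet, as in Lemma \ref{lem:tococycle}. By \eqref{eq:fibersum}, the Bianchi identity and the Yang--Mills equation, the forms $F_n/\mu_n$ satisfy the hypotheses of Lemma \ref{lem:limit}. Their limit $v$ defines a non-zero class in $H^2(X;V)$.

We show that $v$ has zero periods on spheres. Let $f:[0,1]^2\to X$ be a smooth map that sends the boundary to the base point, and let $\hat f$ be one of its lifts to $X_n$. Let $k(s)$ be the holonomy of $A_n$ around the loop $t\mapsto\hat f(s,t)$. Then $k(0)=k(1)=1$ and $k^{-1}k'=\pm\varphi$, where $\varphi(s)$ is the integral over $t$ of $F_n(\partial_s\hat f,\partial_t\hat f)$, transported back to $t=0$ along that loop. In particular, $|k-1|_\op\le C_f\eps_n$ and $\int_0^1k\varphi\,ds=0$. Therefore
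\[
\Bigl|\int_0^1\varphi\,ds\Bigr|=\Bigl|\int_0^1(k-1)\varphi\,ds\Bigr|
\le C_f\eps_n\int_{[0,1]^2}|F_n|\circ\hat f.
\]
By \eqref{eq:fibersum} and Minkowski's inequality, the $\ell^2$ norm of the left side, taken over all lifts, is at most $C_f\eps_n\mu_n$. Parallel transport in $V_n$ converges to parallel transport in $V$. Dividing by $\mu_n$ and passing to the limit gives $\int f^*v=0$.

Hopf's exact sequence
\[
0\to H^2(\pi_1(X);\cH)\to H^2(X;V)\to\Hom(\pi_2(X),\cH)
\]
now shows that $[v]$ comes from $H^2(\pi_1(X);\cH)$. This group vanishes, by the hypothesis applied to the complexification of $\cH$. That contradicts $[v]\ne0$.
\end{proof}

\end{document}
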